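\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand\Tr{{\rm Tr\,}}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\im{{\rm Im\,}}
\newcommand\HS{{\rm HS}}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\begin{document}

\title{A P\'olya-type bound for the Stokes operator\\ in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In any open subset of $\R^d$, $d\ge3$, of finite measure, every eigenvalue of the Stokes operator is shown to be at least $(3/4)^{1/3}=0.908\dots$ times its Weyl term. In three dimensions the previously known factor was $3/5$. The proof associates a closed curve in a Hilbert space with each solenoidal field and counts the curves that enclose a large area. We do not reach the factor $1$ of P\'olya's conjecture.
\end{abstract}

\noindent{\small {\sl Key-words:\/} Stokes operator; P\'olya's conjecture; Berezin--Li--Yau inequality; canonical systems. {\sl MSC (2020):\/} Primary: 35P15; Secondary: 35Q30, 76D07}

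%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\Omega\subset\R^d$ be an open set of finite measure $|\Omega|$ and consider the Stokes eigenvalue problem
\begin{equation}\label{S}
-\Delta u+\nabla p=\nu\,u\,,\qquad {\rm div}\,u=0\,,\qquad u|_{\partial\Omega}=0\,.
\end{equation}
Its eigenvalues $0<\nu_1\le\nu_2\le\dots$ are the min-max values of $\|\nabla u\|^2/\|u\|^2$ on
\[
\mathcal V=\{u\in C_0^\infty(\Omega,\C^d):\ {\rm div}\,u=0\}\,.
\]
We write $N(\lambda)=\#\{k:\nu_k<\lambda\}$ and denote by $\omega_d$ the volume of the unit ball in $\R^d$. For bounded regular domains one has the Weyl law \cite{M}
\[
\nu_k\sim \nu_k^{cl}:=\left(\frac{(2\pi)^d\,k}{(d-1)\,\omega_d\,|\Omega|}\right)^{2/d},\qquad k\to\infty\,.
\]
We are interested in the largest constant $c_d$ such that
\begin{equation}\label{P}
\nu_k\ge c_d\,\nu_k^{cl}\qquad\mbox{for all $k$ and all $\Omega$.}
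\end{equation}
The Weyl law shows that $c_d\le1$. The analogue for \eqref{S} of P\'olya's conjecture \cite{P} is that $c_d=1$.

Ilyin \cite{I1} extended the inequality of Berezin \cite{B} and Li and Yau \cite{LY} to \eqref{S}, in the form $\nu_1+\dots+\nu_k\ge\frac d{d+2}\,k\,\nu_k^{cl}$. This gives $c_d\ge d/(d+2)$. The refinements in \cite{I2} and \cite{YY} add terms of lower order that depend on the shape of $\Omega$, and leave this constant unchanged. Since the constant in the bound for sums is optimal, a better bound for $c_d$ needs a different argument.

In the plane the Stokes eigenvalues lie above those of the scalar Dirichlet Laplacian \cite{Ke}, and the two problems have the same Weyl term. For $d\ge3$ we know of no comparison with the scalar problem that preserves the Weyl term. Discarding the condition ${\rm div}\,u=0$ replaces $d-1$ polarisations by $d$. The purpose of this note is to prove the following estimate, in which the constraint is fully taken into account.

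\begin{thm}\label{count}
Let $d\ge3$ and let $\Omega\subset\R^d$ be open and of finite measure. Then for all $\lambda>0$
\begin{equation}\label{main}
N(\lambda)\le R_d\,\frac{(d-1)\,\omega_d}{(2\pi)^d}\,|\Omega|\,\lambda^{d/2}\,,\qquad
R_d:=\frac{2\,\omega_{d-1}}{\omega_d}\,\frac{(d+1)^{(d-1)/2}}{d^{d/2}}\,.
\end{equation}
In particular $R_3=2/\sqrt3$, and $R_d<\sqrt{2e/\pi}$ in every dimension.
\end{thm}

\begin{rem}
The bound of \cite{I1} yields \eqref{main} with $(1+2/d)^{d/2}$ in place of $R_d$. For $d=3$ the conjectured constant, the new one and the old one are
\[
1<1.1547\dots<2.1516\dots\,.
\]
As $d\to\infty$ the old constant tends to $e$, whereas $R_d<1.3155$.
\end{rem}

In terms of individual eigenvalues the result reads as follows.

\begin{thm}\label{eig}
Under the assumptions of Theorem \ref{count}, inequality \eqref{P} holds with
\[
c_d\ge R_d^{-2/d}\ge (3/4)^{1/3}=0.9085\dots\,.
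\]
For $d=3$ this means that
\[
\nu_k\ge\Big(\frac34\Big)^{1/3}\left(\frac{3\pi^2k}{|\Omega|}\right)^{2/3},\qquad k=1,2,\dots
\]
\end{thm}

\begin{rem}
No regularity, connectedness or boundedness of $\Omega$ is needed. We do not prove that $c_d=1$, and we do not claim that $R_d$ is optimal.
\end{rem}

As in the work of Laptev and Weidl \cite{LW}, we single out one coordinate and use a one-dimensional inequality for operator-valued functions whose constant does not depend on the dimension of the fibre. This inequality is proved in Section 2. Its proof uses the monotone motion of the multipliers of a canonical system, which is classical, see \cite[Ch.~10]{A} and \cite[Ch.~VI]{GK}. The remaining coordinates are treated by the Fourier transform, as in \cite{B,LY}. The main step is the construction in Section 3, which turns a solenoidal field into a closed curve with only $d-1$ components.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
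\section{A one-dimensional inequality for families of closed curves}

Let $\mathcal H$ and $\mathcal G$ be separable complex Hilbert spaces, with scalar products linear in the second argument. Let $B(s):\mathcal H\to\mathcal G$, $0<s<\ell$, be a measurable family of Hilbert--Schmidt operators such that $\int_0^\ell\|B(s)\|_\HS^2\,ds<\infty$. With $\Phi\in L^2((0,\ell),\mathcal H)$ we associate a curve in $\mathcal G$ and a real number,
\[
z_\Phi(s)=\int_0^sB(\sigma)\,\Phi(\sigma)\,d\sigma\,,\qquad
\mathcal A(\Phi)=\im\int_0^\ell\langle z_\Phi,z_\Phi'\rangle\,ds\,.
\]
If $\mathcal G=\C$ and the curve is closed, then $\mathcal A(\Phi)$ is twice the signed area that it encloses.

\begin{thm}\label{curves}
Let $E$ be a finite-dimensional subspace of $L^2((0,\ell),\mathcal H)$ such that every $\Phi\in E\setminus\{0\}$ satisfies
\begin{equation}\label{hyp}
z_\Phi(\ell)=0\qquad\mbox{and}\qquad \int_0^\ell\|\Phi(s)\|^2\,ds<\mathcal A(\Phi)\,.
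\end{equation}
Then
\[
\dim E\le\frac1{2\pi}\int_0^\ell\|B(s)\|_\HS^2\,ds\,.
\]
\end{thm}

\begin{proof}
We first pass to matrices. Let $P_n$ be orthogonal projections of finite rank in $\mathcal G$ that converge strongly to the identity. Replacing $B$ by $P_nB$ replaces $z_\Phi$ by $P_nz_\Phi$ and does not increase the Hilbert--Schmidt norm. The curves remain closed, and by dominated convergence the new values of $\mathcal A(\Phi)$ converge to the old ones. Pointwise convergence of quadratic forms on $E$ is uniform on its unit sphere, so \eqref{hyp} persists for large $n$. We may therefore assume that $\mathcal G=\C^M$.

Put $K(s)=B(s)B(s)^*$. This is an integrable, non-negative matrix-function. If $a$ lies in the kernel of $\int_0^\ell K\,ds$, then $B(s)^*a=0$ almost everywhere. Replacing $\C^M$ by the orthogonal complement of this kernel, we may also assume that
\begin{equation}\label{pos}
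\int_0^\ell K(s)\,ds>0\,.
\end{equation}

Let $\mathcal K=\{\Phi:z_\Phi(\ell)=0\}$. Its orthogonal complement consists of the functions $B(\cdot)^*a$, $a\in\C^M$. For $\Phi,\Psi\in\mathcal K$ an integration by parts gives
\[
-i\int_0^\ell\langle z_\Psi,z_\Phi'\rangle\,ds
=i\int_0^\ell\langle z_\Psi',z_\Phi\rangle\,ds
=\int_0^\ell\langle\Psi,i\,B^*z_\Phi\rangle\,ds\,.
\]
This form is Hermitian and equals $\mathcal A(\Phi)$ for $\Psi=\Phi$. It defines a self-adjoint operator $S$ in $\mathcal K$. By the Arzel\`a--Ascoli theorem the map $\Phi\mapsto z_\Phi$ is compact with values in $C([0,\ell],\C^M)$, so $S$ is compact. By \eqref{hyp} and the min-max principle, $S$ has at least $\dim E$ eigenvalues larger than $1$, counted with multiplicity.

For real $r$ let $U_r(s)$ be the unitary matrix-function defined by
\[
U_r'(s)=i\,r\,K(s)\,U_r(s)\,,\qquad U_r(0)=I\,,
\]
and put $W(r)=U_r(\ell)$. Suppose that $S\Phi=r^{-1}\Phi$ with $0<r<1$. Then $\Phi-irB^*z_\Phi$ is orthogonal to $\mathcal K$, and hence $\Phi=irB^*(z_\Phi+a)$ for some $a\in\C^M$. The function $\zeta=z_\Phi+a$ solves $\zeta'=irK\zeta$ with $\zeta(0)=\zeta(\ell)=a$. Thus $W(r)a=a$ and $\Phi=irB^*U_r\,a$. The multiplicity of the eigenvalue $r^{-1}$ is therefore at most $\dim\ker(W(r)-I)$, and
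\begin{equation}\label{cross}
\dim E\le\sum_{0<r<1}\dim\ker\big(W(r)-I\big)\,.
\end{equation}

The matrix $W(r)$ is entire in $r$, and for real $r$
\[
\frac{dW}{dr}=i\,W(r)\,G(r)\,,\qquad G(r)=\int_0^\ell U_r^*\,K\,U_r\,ds\,.
\]
The matrix $G(r)$ is positive definite. Indeed, if $\langle a,G(r)a\rangle=0$, then $KU_ra=0$ almost everywhere. It follows that $U_r(s)a=a$ for all $s$, and \eqref{pos} forces $a=0$.

Since $W(r)$ is unitary for real $r$, its eigenvalues and eigenvectors can be chosen analytic in $r\in\R$, see \cite[Ch.~II, \S\S1 and 6]{Ka}. Write the eigenvalues as $e^{i\theta_j(r)}$, $j=1,\dots,M$, with $\theta_j$ real-analytic and $\theta_j(0)=0$. If $a_j(r)$ is the corresponding unit eigenvector, then
\[
\theta_j'(r)=\langle a_j(r),G(r)\,a_j(r)\rangle>0\,.
\]
Hence $\theta_j(r)\in2\pi\mathbb Z$ for at most $\theta_j(1)/2\pi$ values of $r\in(0,1)$. Liouville's formula gives $\det W(r)=\exp\big(ir\int_0^\ell\Tr K\,ds\big)$, so that $\sum_j\theta_j(1)=\int_0^\ell\Tr K\,ds$ by continuity. From \eqref{cross} we conclude that
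\[
\dim E\le\frac1{2\pi}\sum_{j=1}^M\theta_j(1)=\frac1{2\pi}\int_0^\ell\|B(s)\|_\HS^2\,ds\,.\qedhere
\]
\end{proof}

\begin{rem}
The constant $1/2\pi$ is optimal. For $\mathcal H=\mathcal G=\C$ and $B=1$, condition \eqref{hyp} holds on the span of the functions $e^{2\pi ins/\ell}$ with $0<n<\ell/2\pi$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Eigenvalue bounds for the Stokes operator}

Fix $\lambda>0$. By the min-max principle there is a subspace $F\subset\mathcal V$ of dimension $N(\lambda)$ such that
\begin{equation}\label{low}
\|\nabla u\|^2<\lambda\,\|u\|^2\,,\qquad u\in F\setminus\{0\}\,.
\end{equation}
We write $x=(t,y)\in\R\times\R^{d-1}$ and denote the dual variables by $(\xi,\eta)$. After a translation, all $u\in F$ are supported in a slab $0<t<T$. Let $\hat u$ be the unitary Fourier transform of $u$ and $\mathcal F_y$ the unitary Fourier transform in $y$ alone. With a parameter $b>0$, to be chosen later, we set
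\[
\Phi_\pm=\frac1{\sqrt2}\,(-i\partial_t\pm b)\,u\,,\qquad Y(\eta)=\frac{(\lambda+b^2-|\eta|^2)_+}{2b}\,.
\]
Both fields $\Phi_\pm$ are supported in $\Omega$, and
\begin{equation}\label{norm}
\|\Phi_+\|^2+\|\Phi_-\|^2=\|\partial_tu\|^2+b^2\|u\|^2\,.
\end{equation}

\medskip\noindent{\it Removing one component.}
For $\eta\ne0$ put $e=\eta/|\eta|$ and $\rho=(b^2+|\eta|^2)^{1/2}$. Decompose $v\in\C\times\C^{d-1}$ as $v=(v_0,\,v_\parallel\,e+v_\perp)$, where $e\cdot v_\perp=0$, and define $\Gamma_\pm(\eta):\C^d\to\C^{d-1}$ by
\[
\Gamma_\pm(\eta)\,v=\pm\,v_\perp+\frac{b\,v_\parallel\mp|\eta|\,v_0}{\rho}\;e\,.
\]
Then $\Gamma_\pm\Gamma_\pm^*=I$, so that $\|\Gamma_\pm\|_\HS^2=d-1$, and
\begin{equation}\label{gamma}
|\Gamma_\pm v|^2=|v|^2-\rho^{-2}\,\big|\,b\,v_0\pm|\eta|\,v_\parallel\big|^2\,.
\end{equation}
Consider the functions
\[
f_\pm(\xi,\eta)=(\xi\pm b)\,\Gamma_\pm(\eta)\,\hat u(\xi,\eta)\,.
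\]
The condition ${\rm div}\,u=0$ reads $|\eta|\,\hat u_\parallel=-\xi\,\hat u_0$, and we use it twice. First, by \eqref{gamma},
\[
|f_\pm|^2=(\xi\pm b)^2\,|\hat u|^2-\rho^{-2}\,(\xi^2-b^2)^2\,|\hat u_0|^2\,.
\]
The last term does not depend on the sign, and therefore
\begin{equation}\label{diff}
|f_+|^2-|f_-|^2=4\,b\,\xi\,|\hat u|^2\,.
\end{equation}
Second, $\hat u_\parallel$ vanishes for $\xi=0$, which gives
\begin{equation}\label{match}
f_+(0,\eta)=f_-(0,\eta)=b\,\big(\hat u_\perp(0,\eta)-\rho^{-1}\,\hat u_0(0,\eta)\,\eta\big)\,.
\end{equation}

\medskip\noindent{\it The closed curve.}
Let $\mathcal H=L^2(\R^{d-1},\C^d)$ and $\mathcal G=L^2(\R^{d-1},\C^{d-1})$. Denote by $\chi_t$ the operator of multiplication by the characteristic function of $\{y:(t,y)\in\Omega\}$, and put
\[
B_\pm(t)=Y^{1/2}\,\Gamma_\pm\,\mathcal F_y\,\chi_t:\ \mathcal H\to\mathcal G\,.
\]
These operators have the jointly measurable kernels
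\[
(2\pi)^{-(d-1)/2}\,Y(\eta)^{1/2}\,\Gamma_\pm(\eta)\,e^{-i\eta\cdot y}\,{\bf 1}_\Omega(t,y)\,,
\]
whence
\begin{equation}\label{hs}
\int_\R\|B_\pm(t)\|_\HS^2\,dt=\frac{(d-1)\,|\Omega|}{(2\pi)^{d-1}}\int_{\R^{d-1}}Y(\eta)\,d\eta\,.
\end{equation}
Define two curves in $\mathcal G$ by
\[
z_\pm(t)=\int_{-\infty}^tB_\pm(\tau)\,\Phi_\pm(\tau,\cdot)\,d\tau\,.
\]
Since $\Phi_\pm$ vanish outside $\Omega$, the factor $\chi_\tau$ can be omitted here. The Fourier transform of $z_\pm'$ with respect to $t$ is therefore $(Y/2)^{1/2}f_\pm$. In particular, \eqref{match} says that $z_+(T)=z_-(T)$.

We now run along $z_+$ and return along $z_-$. Put $\ell=2T$ and
\[
\big(B(s),\Phi(s)\big)=\begin{cases}
\big(B_+(s),\ \Phi_+(s,\cdot)\big)\,,&0<s<T\,,\\[2pt]
\big(-B_-(2T-s),\ \Phi_-(2T-s,\cdot)\big)\,,&T<s<2T\,.
\end{cases}
\]
The family $B$ does not depend on $u$. The map $u\mapsto\Phi$ is linear and, by \eqref{norm}, injective, so the image $E$ of $F$ has dimension $N(\lambda)$. We have $z_\Phi(s)=z_+(s)$ for $s\le T$ and $z_\Phi(s)=z_-(2T-s)$ for $s\ge T$. Thus $z_\Phi(\ell)=0$.

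\medskip\noindent{\it The area.}
The difference $w=z_+-z_-$ vanishes outside $(0,T)$. With $g=z_++z_-$, an integration by parts yields
\begin{align*}
\mathcal A(\Phi)&=\im\int_0^T\big(\langle z_+,z_+'\rangle-\langle z_-,z_-'\rangle\big)\,dt\\
&=\frac12\,\im\int_0^T\big(\langle w,g'\rangle+\langle g,w'\rangle\big)\,dt
=\im\int_\R\langle w,g'\rangle\,dt\,.
\end{align*}
The Fourier transforms of $w$ and $g'$ with respect to $t$ are
\[
(Y/2)^{1/2}\,\frac{f_+-f_-}{i\xi}\qquad\mbox{and}\qquad (Y/2)^{1/2}\,(f_++f_-)\,.
\]
By Plancherel's theorem and \eqref{diff},
\[
\mathcal A(\Phi)=\int_{\R^d}Y\,\frac{|f_+|^2-|f_-|^2}{2\xi}\,d\xi\,d\eta
=\int_{\R^d}(\lambda+b^2-|\eta|^2)_+\,|\hat u|^2\,d\xi\,d\eta\,.
\]
Dropping the positive part and using \eqref{low} and \eqref{norm}, we find for $u\in F\setminus\{0\}$
\[
\mathcal A(\Phi)\ge(\lambda+b^2)\,\|u\|^2-\|\nabla_yu\|^2
>\|\partial_tu\|^2+b^2\|u\|^2=\int_0^\ell\|\Phi(s)\|^2\,ds\,.
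\]
Both conditions in \eqref{hyp} are now verified.

\begin{proof}[Proof of Theorem \ref{count}]
Theorem \ref{curves} and \eqref{hs} give
\[
N(\lambda)\le\frac{2\,(d-1)\,|\Omega|}{(2\pi)^d}\int_{\R^{d-1}}Y\,d\eta
=\frac{(d-1)\,|\Omega|}{(2\pi)^d}\;\frac{2\,\omega_{d-1}}{d+1}\;\frac{(\lambda+b^2)^{(d+1)/2}}{b}\,.
\]
The last factor is smallest for $b^2=\lambda/d$, and this choice gives \eqref{main}. The logarithmic convexity of Euler's gamma function implies
\[
\frac{\omega_{d-1}}{\omega_d}=\frac1{\sqrt\pi}\,\frac{\Gamma(d/2+1)}{\Gamma((d+1)/2)}\le\Big(\frac{d+1}{2\pi}\Big)^{1/2},
\]
and hence $R_d\le\sqrt{2/\pi}\,(1+1/d)^{d/2}<\sqrt{2e/\pi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eig}]
For $\lambda>\nu_k$ we have $N(\lambda)\ge k$. Letting $\lambda$ decrease to $\nu_k$ in \eqref{main}, we obtain $\nu_k\ge R_d^{-2/d}\,\nu_k^{cl}$. The values
\[
R_3=\frac2{\sqrt3}\,,\qquad R_4=\frac{5\sqrt5}{3\pi}\,,\qquad R_5=\frac{27}{10\sqrt5}
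\]
give $R_d^{-2/d}=(3/4)^{1/3}$, $0.918\dots$ and $0.927\dots$, respectively. For $d\ge6$ we have
\[
R_d^{-2/d}>\Big(\frac{\pi}{2e}\Big)^{1/6}>\Big(\frac9{16}\Big)^{1/6}=\Big(\frac34\Big)^{1/3}.\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}\small

\bibitem{A} F.~V. Atkinson, {\it Discrete and Continuous Boundary Problems}, Academic Press, New York, 1964.

\bibitem{B} F.~A. Berezin, Covariant and contravariant symbols of operators, {\it Math. USSR Izv.} {\bf 6} (1972), 1117--1151.

\bibitem{GK} I.~C. Gohberg and M.~G. Krein, {\it Theory and Applications of Volterra Operators in Hilbert Space}, Amer. Math. Soc., Providence, 1970.

\bibitem{I1} A.~A. Ilyin, On the spectrum of the Stokes operator, {\it Funct. Anal. Appl.} {\bf 43} (2009), 254--263.

\bibitem{I2} A.~A. Ilyin, Lower bounds for the spectrum of the Laplace and Stokes operators, {\it Discrete Contin. Dyn. Syst.} {\bf 28} (2010), 131--146.

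\bibitem{Ka} T. Kato, {\it Perturbation Theory for Linear Operators}, 2nd ed., Springer, Berlin, 1976.

\bibitem{Ke} J.~P. Kelliher, Eigenvalues of the Stokes operator versus the Dirichlet Laplacian in the plane, {\it Pacific J. Math.} {\bf 244} (2010), 99--132.

\bibitem{LW} A. Laptev and T. Weidl, Sharp Lieb--Thirring inequalities in high dimensions, {\it Acta Math.} {\bf 184} (2000), 87--111.

\bibitem{LY} P. Li and S.-T. Yau, On the Schr\"odinger equation and the eigenvalue problem, {\it Comm. Math. Phys.} {\bf 88} (1983), 309--318.

\bibitem{M} G. M\'etivier, Valeurs propres d'op\'erateurs d\'efinis par la restriction de syst\`emes variationnels \`a des sous-espaces, {\it J. Math. Pures Appl.} {\bf 57} (1978), 133--156.

\bibitem{P} G. P\'olya, On the eigenvalues of vibrating membranes, {\it Proc. London Math. Soc.} {\bf 11} (1961), 419--433.

\bibitem{YY} S. Y{\i}ld{\i}r{\i}m Yolcu and T. Yolcu, Multidimensional lower bounds for the eigenvalues of Stokes and Dirichlet Laplacian operators, {\it J. Math. Phys.} {\bf 53} (2012), 043508.

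\end{thebibliography}

\end{document}
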